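# Nearly Optimal Online Speed-Scaling, With and Without Predictions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A speed-scalable processor with power function $s^\alpha$ must meet the deadlines of jobs that arrive online, and it holds untrusted predictions of those jobs. We strengthen the guarantee of Antoniadis, Jabbarzade and Shahkarami for this problem. Our algorithm needs no advance bound on the prediction error, it accepts predicted workloads, and it lowers their robustness factor $2^{\alpha-1}\alpha^\alpha$ to $(1+O(1/\alpha))\,e^{\alpha-1}/\alpha$. The last improvement comes from a new algorithm for the problem without predictions, which asymptotically matches the known lower bound and reduces the ratio for $\alpha=3$ from $6.7$ to $2.82$. We also determine the optimal robustness of $(1+\varepsilon)$-consistent algorithms as $\varepsilon\to0$, including the leading constant. Finally, we show that for large $\alpha$ the exponential rate of the entire consistency–robustness curve is given by randomized online bidding.

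## 1 Introduction

Lowering the speed of a processor saves energy, but the postponed work may have to be done at a much higher speed later. The model of Yao, Demers and Shenker [14] captures this tension. Each job $j$ has a release time $r_j$, a deadline $d_j>r_j$ and a workload $w_j>0$, and becomes known at time $r_j$. A preemptive schedule must process $w_j$ units of job $j$ within $[r_j,d_j)$. If its speed is $s(t)$, it consumes energy $\int s(t)^\alpha dt$, where $\alpha>1$ is a constant.

A *learning-augmented* algorithm additionally receives a forecast of the input. It should be nearly optimal when the forecast is right (*consistency*), have a bounded competitive ratio whatever the forecast (*robustness*), and deteriorate gradually with the error (*smoothness*).

**Previous prediction setups and our setup.** Bamas et al. [4] predict workloads. Antoniadis, Jabbarzade and Shahkarami [2] take the workloads as known and predict release times and deadlines, with maximum relative error $\eta$. Their algorithm has parameters $0\le\lambda<1/2$ and $0\le\mu\le1$, and their main theorem bounds its competitive ratio by

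$$\min\left\{\Big(\frac1{1-\mu}\Big)^{\alpha-1}\Big(\frac{1+2\eta}{1-2\lambda}\Big)^{\alpha-1},\ \frac{2^{\alpha-1}\alpha^\alpha}{\mu^{\alpha-1}}\right\}.\tag{1}$$

The first term is proved for $\eta<\lambda$. The user must therefore guess the error, and pays for the guess even when the prediction is exact. The authors ask whether workloads can be predicted as well. We use their setup, extended by predicted workloads with multiplicative error $1+\xi$. Their model is the case $\xi=0$.

**Our contribution.** Define

$$\rho_\alpha=\min_{b>0}\frac{e^{b(\alpha-1)}-1}{(\alpha-1)\,b^{\alpha}}.$$

In Section 3 we prove the following.

**Theorem 1.** *For every $0<\mu<1$ there is a deterministic algorithm, which knows neither $\eta$ nor $\xi$, with competitive ratio at most*

$$\min\left\{\Big(\frac1{1-\mu}\Big)^{\alpha-1}\Big(\frac{1+2\eta}{1-2\eta}\Big)^{\alpha-1}(1+\xi)^{2\alpha},\ \frac{\rho_\alpha}{\mu^{\alpha-1}}\right\}.$$

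*The first term is read as $\infty$ when $\eta\ge1/2$.*

For $\xi=0$, the first term is what (1) would give if $\lambda$ were tuned in hindsight. The second term is smaller than in (1) for all $\alpha$, because $\rho_\alpha\le e^{\alpha-1}<\alpha^\alpha$. For $\alpha=3$ its constant falls from $108$ to $2.82$. This rests on a new result for the classical problem.

**Theorem 2.** *Without predictions there is a deterministic $\rho_\alpha$-competitive algorithm. Moreover $\rho_2<1.55$, $\rho_3<2.82$, and*

$$\rho_\alpha\le e^{1/(2\alpha-1)}\cdot\frac{e^{\alpha-1}}{\alpha}.$$

No online algorithm has a ratio below $e^{\alpha-1}/\alpha$ [5]. Hence the optimal competitive ratio is $(1+O(1/\alpha))\,e^{\alpha-1}/\alpha$.

We then ask for the best possible trade-off. Let $R_\alpha(C)$ be the infimum of the robustness over all $C$-consistent algorithms, and put $\Gamma_\alpha=(\alpha-1)^2/(2\alpha)$. Section 4 determines $R_\alpha$ asymptotically near $C=1$.

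**Theorem 3.** *For $0<\varepsilon<\Gamma_\alpha/2$ we have $R_\alpha(1+\varepsilon)\ge\frac1\alpha(\Gamma_\alpha/\varepsilon-2)^{\alpha-1}$. Conversely, for fixed $\alpha$ and $\varepsilon\to0$ there is a deterministic algorithm with robustness*

$$(1+o(1))\,\frac1\alpha\Big(\frac{\Gamma_\alpha}{\varepsilon}\Big)^{\alpha-1}$$

*whose competitive ratio is at most $1+\varepsilon+O(\eta+\xi)$ whenever $\eta,\xi\le1/4$.*

For $\alpha=3$, the robustness at consistency $1+\varepsilon$ is asymptotically $432/\varepsilon^2$ in (1), whereas the optimum is $4/(27\varepsilon^2)$. Section 4 also shows that a loss linear in $\eta$ cannot be avoided.

Section 5 covers the rest of the curve for large $\alpha$. In *online bidding*, a player makes increasing bids until one reaches an unknown target, and pays their sum. Let $\beta(c)$ be the optimal robustness of a $c$-consistent randomized bidder, defined precisely in that section.

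**Theorem 4.** *For every $c>1$, $\ \lim_{\alpha\to\infty}R_\alpha(c^\alpha)^{1/\alpha}=\beta(c)$.*

The lower bounds in Theorems 3 and 4 hold for randomized algorithms, and already when the number of jobs and all workloads are known. We do not determine $R_\alpha(C)$ exactly when both $\alpha$ and $C$ are fixed.

### 1.1 Related Work

#### 1.1.1 Online Energy-Efficient Scheduling

Yao et al. [14] gave the optimal offline algorithm YDS and the online algorithms AVR and OA. The constant in (1) is the bound for AVR. Bansal, Kimbrel and Pruhs [6] proved that OA is $\alpha^\alpha$-competitive, and used the Hardy–Littlewood maximal inequality to obtain an algorithm with ratio $2(\alpha/(\alpha-1))^\alpha e^\alpha$. The algorithm qOA of Bansal et al. [5] has ratio $2.4$ for $\alpha=2$ and $6.7$ for $\alpha=3$. To our knowledge these were the best previous bounds.

Our algorithm for Theorem 2 uses the randomized doubling familiar from online bidding [7]. Charging work its marginal cost is standard in primal-dual analyses such as [11].

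#### 1.1.2 Further Results on Learning-Augmented Algorithms

The framework goes back to [12, 13]. Bamas et al. [4] obtain consistency $1+\varepsilon$ with robustness $O(\alpha/\varepsilon)^\alpha$ for windows of equal length, and extend consistency and robustness to general windows. They also show that robustness of order $\varepsilon^{1-\alpha}$ is necessary for fixed $\alpha$.

Balkanski et al. [3] treat more general objectives. For deadlines they obtain robustness $O(4^{\alpha^2}/\varepsilon^{\alpha-1})$. Their error is the cost of the jobs that are not predicted exactly, and is incomparable with $\eta$.

We take two ideas from [2, 4]: shrinking the predicted windows, and dividing the processor between a trusting and a safe schedule. The trade-off for randomized bidding is studied in [1, 9].

## 2 Preliminaries

Times are real numbers and intervals are half-open. A *region* is a finite union of bounded intervals. For an interval $I$, let $kI$ be the interval with the same midpoint and $k$ times the length.

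Jobs are numbered in order of arrival, and $W_j=[r_j,d_j)$ is the *window* of job $j$. We write $w(U)$ for the total workload of the jobs with $W_j\subseteq U$. The $L^\alpha$ norm is $\|\cdot\|$, so speed $s$ costs energy $\|s\|^\alpha$. The optimal speed function is $s^*$, and $\mathrm{OPT}=\|s^*\|^\alpha$.

We use four standard facts.

- **(F1)** Speed $s$ suffices to meet all deadlines if and only if $w(I)\le\int_Is$ for every interval $I$. In that case Earliest Deadline First (EDF) meets them. We may therefore let jobs share the processor, and add or average schedules.
- **(F2)** The YDS schedule [14] runs each job at a constant speed. Its speed function is a step function, and is at least the speed of job $j$ throughout $W_j$.
- **(F3)** If finitely many intervals each have at least a $1-\gamma$ fraction of their length in a set $G$, then their union $U$ satisfies $|U\cap G|\ge(1-2\gamma)|U|$. To see this, pass to a subfamily with the same union that covers no point three times.
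- **(F4)** Let $\mathcal Mf(t)$ be the supremum of the averages of $f\ge0$ over intervals containing $t$. Then $|\{\mathcal Mf>z\}|\le\frac2z\int f$, and $\mathcal M$ is bounded on $L^p$ for each $p>1$ (Hardy–Littlewood).

**Prediction setup.** The algorithm initially receives a nonempty list of predicted jobs, with windows $\hat W_j=[p_j,q_j)$ and workloads $\hat w_j>0$. As in [2], let

$$\eta_j=\frac{\max\{|p_j-r_j|,\,|q_j-d_j|\}}{q_j-p_j},\qquad\eta=\max_j\eta_j.$$

Let $\xi\ge0$ be minimal such that every ratio $\omega_j=w_j/\hat w_j$ lies in $[(1+\xi)^{-1},1+\xi]$. If a job is unpredicted or never arrives, set $\eta=\infty$.

Let $\hat s$ be the YDS speed function of the predicted instance. Let $\sigma_j$ be the speed of job $j$ in that schedule and $\tau_j=\hat w_j/\sigma_j$ its running time. The predicted energy is $\hat{\mathcal E}=\|\hat s\|^\alpha=\sum_j\tau_j\sigma_j^\alpha$.

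**Performance guarantees.** An algorithm is *$C$-consistent* if its energy is at most $C\cdot\mathrm{OPT}$ whenever $\eta=\xi=0$. It is *$R$-robust* if its energy is always at most $R\cdot\mathrm{OPT}$. Replacing the speed of a randomized algorithm by its expectation preserves (F1) and does not increase the expected energy. Lower bounds therefore need only treat deterministic algorithms.

**Shrinking of intervals.** For $\xi=0$ the first lemma appears in [2].

**Lemma 1.** $\hat{\mathcal E}\le(1+2\eta)^{\alpha-1}(1+\xi)^\alpha\,\mathrm{OPT}$.

*Proof.* Let $\tau_j^*$ be the running times in the optimal schedule. If $\hat W_j\subseteq I$, then $W_j\subseteq(1+2\eta)I$. By (F1), the running times $\tau_j^*/(1+2\eta)$ thus fit into the predicted windows. Processing each $\hat w_j$ at constant speed in that time gives the bound. ∎

The next lemma shrinks the windows adaptively and never revises a commitment. Call job $j$ *regular* if jobs $1,\dots,j$ were all predicted and all have error below $1/2$. For such $j$ let $g_j=1/(1-2\max_{i\le j}\eta_i)$, and let $g_0=1$.

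**Lemma 2.** *When a regular job $j$ arrives, one can fix a function $a_j\ge0$ supported in $W_j\cap\hat W_j$ such that $\int a_j=\tau_j$ and $\sum_{i\le j}a_i\le g_j$ everywhere.*

*Proof.* After $j$ arrivals we also keep a tentative function $a_k$ for each outstanding predicted job. It has integral $\tau_k$ and support in $g_j^{-1}\hat W_k$, and all fixed and tentative functions together sum to at most $g_j$. Tentative functions may lie in the past. Initially, $a_k$ indicates when the predicted schedule runs job $k$.

When job $j$ arrives, let $f=g_{j-1}-\sum_{i<j}a_i$, so that $0\le f\le g_{j-1}$. Fix an interval $I$ and let $I^+=(g_j/g_{j-1})I$. A tentative job $k$ with $g_j^{-1}\hat W_k\subseteq I$ has $g_{j-1}^{-1}\hat W_k\subseteq I^+$. The total running time of these jobs is therefore at most

$$\int_{I^+}f\le\int_If+g_{j-1}\big(|I^+|-|I|\big)=\int_I(f+g_j-g_{j-1}).$$

By (F1), the tentative functions, including that of job $j$, can be chosen again inside the smaller windows with sum at most $f+g_j-g_{j-1}$. This restores the invariant. Since $g_j^{-1}\hat W_j\subseteq W_j$, we may now fix $a_j$. ∎

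**Labels.** We attach a speed, its *label*, to each infinitesimal piece of work. Intuitively, it is the speed at which that piece would run in the optimal schedule for the work seen so far.

**Lemma 3.** *When job $j$ arrives, one can compute a measure $\nu_j$ on $(0,\infty)$ of mass $w_j$ with the following properties, where $y_j(u)=\nu_j((0,u])$.*

*(a) For every $u>0$ and every region $U$, $\ \sum_{j:W_j\subseteq U}y_j(u)\le u|U|$.*

*(b) $\sum_j\int\alpha v^{\alpha-1}d\nu_j(v)\le\mathrm{OPT}$.*

*(c) The top label $v_j=\min\{u:y_j(u)=w_j\}$ is at most $s^*(t)$ for all $t\in W_j$.*

The proof is in Appendix A.

## 3 General Case

### 3.1 Algorithm Layers

Let $b$ attain the minimum in the definition of $\rho_\alpha$. When job $j$ arrives, Layers is handed a measure $\nu_j'\le\nu_j$, whose mass is the amount of job $j$ that it must process.

For each $u>0$ it simulates a processor of speed $u$ that runs EDF. On this processor, job $j$ has window $W_j$ and workload

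$$z_j(u)=\nu_j'\big((ue^{-b},u]\big).$$

Let $B_j(t)$ be the set of all $u$ whose processor works on job $j$ at time $t$. The real processor works on job $j$ at rate $|B_j(t)|/b$.

**Lemma 4.** *Layers completes its work on time, with energy at most $\rho_\alpha\sum_j\int\alpha v^{\alpha-1}d\nu_j'(v)$.*

*Proof.* Since $z_j(u)\le y_j(u)$, Lemma 3(a) and (F1) show that every simulated processor meets its deadlines. Processor $u$ spends time $z_j(u)/u$ on job $j$. The real work done on job $j$ within $W_j$ is therefore

$$\frac1b\int_0^\infty\frac{z_j(u)}u\,du=\frac1b\int\Big(\int_v^{ve^b}\frac{du}u\Big)d\nu'_j(v)=\int d\nu_j'.$$

The total speed is $|B(t)|/b$, where $B(t)$ is the disjoint union of the sets $B_j(t)$. Every measurable $B\subseteq(0,\infty)$ satisfies $|B|^\alpha\le\int_B\alpha u^{\alpha-1}du$, because the integrand is increasing. Hence the energy is at most

$$b^{-\alpha}\sum_j\int_0^\infty\alpha u^{\alpha-1}\frac{z_j(u)}u\,du=b^{-\alpha}\sum_j\int\Big(\int_v^{ve^b}\alpha u^{\alpha-2}du\Big)d\nu_j'(v)=\rho_\alpha\sum_j\int\alpha v^{\alpha-1}d\nu_j'(v).\qquad∎$$

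*Proof of Theorem 2.* Take $\nu_j'=\nu_j$ and apply Lemmas 4 and 3(b). The numerical bounds follow from $b=1.6$ and $b=1.4$. The choice $b=1$ gives $\rho_\alpha\le e^{\alpha-1}$. The choice $b=\alpha/(\alpha-1)$ gives $\rho_\alpha\le\frac{e^\alpha}\alpha(1-1/\alpha)^{\alpha-1}$, and the last claim follows from $\ln\frac\alpha{\alpha-1}\ge\frac2{2\alpha-1}$. ∎

### 3.2 Algorithm LayersWithPredictions

**Preprocessing.** Compute the YDS schedule of the predicted instance.

**Online step.** When job $j$ arrives, compute $\nu_j$ from all jobs seen so far. If $j$ is regular, also compute its *proposed rate* $x_j=a_jw_j/\tau_j$, using Lemma 2. Define two prices,

$$\Delta_j=\Big\|\sum_{i\le j}x_i\Big\|^\alpha-\Big\|\sum_{i<j}x_i\Big\|^\alpha,\qquad\Delta_j'=\rho_\alpha\int\alpha v^{\alpha-1}d\nu_j(v),$$

with $\Delta_j=\infty$ if $j$ is not regular. If $(1-\mu)^{1-\alpha}\Delta_j\le\mu^{1-\alpha}\Delta_j'$, process job $j$ at rate $x_j$. Otherwise hand $\nu_j$ to Layers. The speed is the sum of the two parts. By Lemmas 2 and 4 the schedule is feasible.

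**Lemma 5.** *The energy is at most $\sum_j\min\{(1-\mu)^{1-\alpha}\Delta_j,\ \mu^{1-\alpha}\Delta_j'\}$.*

*Proof.* Let $s_1$ be the sum of the accepted proposals and $s_2$ the speed of Layers. By convexity,

$$(s_1+s_2)^\alpha\le(1-\mu)^{1-\alpha}s_1^\alpha+\mu^{1-\alpha}s_2^\alpha.$$

Again by convexity, adding $x_j$ to the earlier accepted proposals costs no more than adding it to all earlier proposals. So $\|s_1\|^\alpha$ is at most the sum of $\Delta_j$ over the accepted jobs. By Lemma 4, $\|s_2\|^\alpha$ is at most the sum of $\Delta_j'$ over the other jobs. ∎

*Proof of Theorem 1.* Robustness follows from Lemma 5, since $\sum_j\Delta_j'\le\rho_\alpha\mathrm{OPT}$. If $\eta<1/2$, all jobs are regular and $\sum_ja_j\le1/(1-2\eta)$. Jensen's inequality then gives

$$\sum_j\Delta_j=\Big\|\sum_ja_j\omega_j\sigma_j\Big\|^\alpha\le(1-2\eta)^{1-\alpha}\sum_j\tau_j(\omega_j\sigma_j)^\alpha\le(1-2\eta)^{1-\alpha}(1+\xi)^\alpha\hat{\mathcal E}.$$

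Lemmas 5 and 1 now give the first term. ∎

## 4 Consistency Close to One

The optimal constant requires two changes. Each piece of work gets an energy budget determined by its label. Work that exceeds its budget is moved to times when the predicted speed is low.

### 4.1 Algorithm Capped

The parameters are $\kappa>0$ and $0<\gamma<1/2$. In this subsection, $K$ denotes constants that depend only on $\alpha$ and $\gamma$. A job that is not regular is treated entirely as *overflow*. A regular job is divided into three parts on arrival.

1. **Overflow.** Put $\bar a_j=\min\{a_j,(1-\sum_{i<j}a_i)^+\}$ and $a_j'=\min\{1,\omega_j\}\,\bar a_j$. The *base workload* is $w_j'=\sigma_j\int a_j'$, and the overflow is $w_j-w_j'$. All overflow is scheduled by Theorem 2, as a separate instance.

2. **Fast part.** Let $\nu_j$ now denote the labels of the instance with windows $W_j$ and workloads $w_j'$, omitting jobs with $w'_j=0$. Put
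$$\theta_j(v)=\min\Big\{1,\Big(\frac v{\kappa\sigma_j}\Big)^{(\alpha-1)/\alpha}\Big\},\qquad f_j=\int\theta_j\,d\nu_j.$$
Process $f_j$ units at rate $\sigma_ja_j'f_j/w_j'$. Let $h$ be the sum of these rates.

3. **Slow part.** Choose a region $S_j\subseteq W_j$ of length $\gamma|W_j|$ on which $\hat s$ is smallest, and let $P_j=\max_{S_j}\hat s$. Thus $\hat s\ge P_j$ on $W_j\setminus S_j$. Process the remaining $m_j=w_j'-f_j$ units uniformly on $S_j$. Let $x$ be the sum of these rates.

The schedule is feasible by construction. Since $\sum_ja_j'\le\sum_j\bar a_j\le1$, fact (F2) gives $h\le\hat s$. Two applications of Jensen's inequality give

$$\|h\|^\alpha\le\sum_j\sigma_j^{\alpha-1}w_j'\Big(\frac{f_j}{w_j'}\Big)^\alpha\le\sum_j\int\sigma_j^{\alpha-1}\theta_j^\alpha\,d\nu_j.\tag{2}$$

For the slow part we claim that

$$\|x\|^\alpha\le K\sum_j\int(1-\theta_j)\,v^{\alpha-1}d\nu_j.\tag{3}$$

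Apply Lemma 4 with $d\nu_j'=(1-\theta_j)\,d\nu_j$. This gives a schedule for the workloads $m_j$ whose speed $z$ satisfies a bound of the form (3). For every function $f\ge0$,

$$\int xf\le\frac1\gamma\sum_j\frac{m_j}{|W_j|}\int_{W_j}f\le\frac1\gamma\int z\,\mathcal Mf.$$

By Hölder's inequality, (F4) and duality, $\|x\|\le K\|z\|$. This proves (3).

**Lemma 6 (Robustness).** *The energy of Capped is at most $\big((\alpha\kappa^{\alpha-1})^{-1/\alpha}+K\big)^\alpha\,\mathrm{OPT}$.*

*Proof.* The base and overflow instances each have optimum at most $\mathrm{OPT}$. We have $\sigma_j^{\alpha-1}\theta_j^\alpha\le(v/\kappa)^{\alpha-1}$, so (2) and Lemma 3(b) give $\|h\|^\alpha\le\mathrm{OPT}/(\alpha\kappa^{\alpha-1})$. By (3) and Theorem 2, the other two parts each have norm at most $K\,\mathrm{OPT}^{1/\alpha}$. The triangle inequality finishes the proof. ∎

The following function governs both the upper and the lower bound:

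$$\varphi(t)=t^{\alpha-1}+\alpha-(\alpha+1)\,t^{(\alpha-1)/(\alpha+1)}\quad(0\le t\le1),\qquad\varphi(t)=0\quad(t\ge1).$$

It is nonnegative, and $\int_0^1\varphi=\frac1\alpha+\alpha-\frac{(\alpha+1)^2}{2\alpha}=\Gamma_\alpha$.

**Lemma 7 (Consistency).** *If $\kappa$ is small enough in terms of $\alpha$ and $\gamma$, then on every input*

$$\|h+x\|^\alpha\le\Big(1+\frac{(1+2\gamma)^\alpha}{1-2\gamma}\,\Gamma_\alpha\kappa\Big)\hat{\mathcal E}.$$

*Proof.* Distinguishing the cases $x\le\gamma h$ and $x>\gamma h$ gives

$$(h+x)^\alpha\le h^\alpha+\alpha x(h+x)^{\alpha-1}\le h^\alpha+\alpha x\big((1+\gamma)\hat s\big)^{\alpha-1}+Kx^\alpha.$$

Integrate this, and use (2), (3) and $\sum_j\sigma_j^{\alpha-1}w_j'\le\hat{\mathcal E}$. We obtain $\|h+x\|^\alpha-\hat{\mathcal E}\le\sum_j\int L_j\,d\nu_j$, where

$$L_j(v)=(\theta_j^\alpha-1)\sigma_j^{\alpha-1}+\alpha(1-\theta_j)\Big[\big((1+\gamma)P_j\big)^{\alpha-1}+Kv^{\alpha-1}\Big].$$

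*Step 1: the loss of one piece.* Put $\Lambda=1+2\gamma$, $Q_j=\Lambda P_j$, and

$$\Phi(v,Q)=Q^{\alpha-1}\varphi\big(v/(\kappa Q)\big),\qquad\Phi(v,0)=0.$$

We show that $L_j(v)\le\Phi(v,Q_j)$. If $\theta_j(v)=1$, then $L_j(v)=0$. Otherwise write $\theta=\theta_j(v)$ and $A=(v/\kappa)^{\alpha-1}$, so that $\sigma_j^{\alpha-1}=A\theta^{-\alpha}$. Take $\kappa$ so small that $((1+\gamma)/\Lambda)^{\alpha-1}+K\kappa^{\alpha-1}\le1$. Then the square bracket is at most $B=\max\{Q_j^{\alpha-1},A\}$. The weighted AM–GM inequality gives

$$L_j(v)\le A+\alpha B-\big(A\theta^{-\alpha}+\alpha\theta B\big)\le A+\alpha B-(\alpha+1)\big(AB^\alpha\big)^{1/(\alpha+1)}=\Phi(v,Q_j).$$

*Step 2: summing the losses.* Let

$$\psi(v,Q)=-\partial_v\Phi(v,Q)=\frac{dA}{dv}\Big(\big(Q^{\alpha-1}/A\big)^{\alpha/(\alpha+1)}-1\Big)^+.$$

This function is nonnegative, nondecreasing in $Q$, and zero at $Q=0$. For $q>0$, apply (F3) and Lemma 3(a) to the union of the windows with $Q_j\ge q$. This yields

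$$\sum_{j:Q_j\ge q}y_j(u)\le\frac u{1-2\gamma}\,\big|\{\Lambda\hat s\ge q\}\big|.$$

Integrating over $q$ with respect to $d_q\psi(u,q)$ gives

$$\sum_j\psi(u,Q_j)\,y_j(u)\le\frac1{1-2\gamma}\int u\,\psi\big(u,\Lambda\hat s(t)\big)\,dt.$$

Now integrate over $u$. The left side becomes $\sum_j\int\Phi(v,Q_j)\,d\nu_j(v)$. On the right side,

$$\int_0^\infty u\,\psi(u,Q)\,du=\int_0^\infty\Phi(v,Q)\,dv=\Gamma_\alpha\kappa Q^\alpha,$$

so that side becomes $\Gamma_\alpha\kappa\Lambda^\alpha\hat{\mathcal E}/(1-2\gamma)$. ∎

**Lemma 8 (Smoothness).** *If $\eta<1/2$, the overflow is processed with energy at most $\rho_\alpha\big(\frac{1+\xi}{1-2\eta}-1\big)^\alpha\hat{\mathcal E}$.*

*Proof.* The rates $\sigma_j(\omega_ja_j-a_j')$ form a feasible schedule for the overflow. We have

$$0\le\omega_ja_j-a_j'\le(1+\xi)(a_j-\bar a_j)+\xi\bar a_j,\qquad\sum_j\bar a_j=\min\Big\{1,\sum_ja_j\Big\}.$$

By Lemma 2 and (F2), this schedule has speed at most $\big(\frac{1+\xi}{1-2\eta}-1\big)\hat s$. Now apply Theorem 2. ∎

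*Proof of the upper bound in Theorem 3.* Fix $\gamma$ and set $\kappa=(1-2\gamma)(1+2\gamma)^{-\alpha}\varepsilon/\Gamma_\alpha$. For small $\varepsilon$, Lemmas 7, 8 and 1 bound the competitive ratio by

$$\Big((1+\varepsilon)^{1/\alpha}+\rho_\alpha^{1/\alpha}\Big(\frac{1+\xi}{1-2\eta}-1\Big)\Big)^\alpha(1+2\eta)^{\alpha-1}(1+\xi)^\alpha.$$

For $\eta,\xi\le1/4$ this is $1+\varepsilon+O(\eta+\xi)$, with a constant depending only on $\alpha$. By Lemma 6, the robustness is $(1+o(1))/(\alpha\kappa^{\alpha-1})$ as $\varepsilon\to0$. Letting $\gamma$ tend to $0$ sufficiently slowly gives the claim. ∎

### 4.2 Lower Bounds

Consider an instance $J$ with increasing release times and common deadline $1$. Let $J^i$ be obtained by moving all jobs after the $i$-th to the window $[D,2D)$, for a large $D$. This changes neither the workloads nor the number of jobs. Given the same prediction, an algorithm behaves identically on $J$ and $J^i$ until job $i+1$ is released in $J$. As $D\to\infty$, $\mathrm{OPT}(J^i)$ tends to the optimum of the first $i$ jobs.

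*Proof of the lower bound in Theorem 3.* Consider a $(1+\varepsilon)$-consistent, $R$-robust algorithm. Put $\kappa=1/\big(2+(\alpha R)^{1/(\alpha-1)}\big)$. For $i=1,\dots,N$ let

$$t_i=i/N,\qquad\sigma_i=t_i^{1/(\alpha+1)},\qquad\ell_i=\kappa/(N\sigma_i).$$

Then $\delta=\sum_i\ell_i\le\kappa(\alpha+1)/\alpha\le2\kappa<1$. Divide $[0,\delta)$ into consecutive slots of lengths $\ell_1,\dots,\ell_N$.

In the instance $J$, a job of workload $\kappa/N$ arrives at the start of each slot, and a job of workload $1-\delta$ arrives at time $\delta$. All deadlines are $1$, and the prediction is $J$. Running at speed $\sigma_i$ in slot $i$ and at speed $1$ afterwards shows that

$$\mathrm{OPT}\le\mathcal E_0:=\sum_i\ell_i\sigma_i^\alpha+1-\delta\le1.$$

Let $s_i$ be the algorithm's average speed in slot $i$. The first $i$ jobs can be run in $[2\kappa,1)$ with energy $(\kappa t_i)^\alpha(1-2\kappa)^{1-\alpha}$. Robustness on $J^i$, with $D\to\infty$, therefore gives

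$$\sum_{k\le i}\ell_ks_k^\alpha\le R(\kappa t_i)^\alpha(1-2\kappa)^{1-\alpha}=\frac\kappa\alpha t_i^\alpha\le\frac\kappa N\sum_{k\le i}t_k^{\alpha-1}.$$

The multipliers $\pi_i=t_i^{-\alpha(\alpha-1)/(\alpha+1)}$ are decreasing and at least $1$. Summation by parts yields

$$\sum_i(\pi_i-1)\ell_is_i^\alpha\le\frac\kappa N\sum_i(\pi_i-1)t_i^{\alpha-1}.\tag{4}$$

After time $\delta$, at least $1-\delta+\kappa-\sum_i\ell_is_i$ work remains. Since $s^\alpha\ge1+\alpha(s-1)$, this work costs at least $1-\delta+\alpha(\kappa-\sum_i\ell_is_i)$. So the algorithm's energy $\mathcal E$ on $J$ satisfies

$$\varepsilon\ge\mathcal E-\mathcal E_0\ge\alpha\kappa+\sum_i\ell_i\big(s_i^\alpha-\alpha s_i-\sigma_i^\alpha\big).$$

Using (4) and the inequality $\pi s^\alpha-\alpha s\ge-(\alpha-1)\pi^{-1/(\alpha-1)}$, we get

$$\varepsilon\ge\frac\kappa N\sum_i\Big(\alpha-(\alpha-1)\frac{\pi_i^{-1/(\alpha-1)}}{\sigma_i}-(\pi_i-1)t_i^{\alpha-1}-\sigma_i^{\alpha-1}\Big)=\frac\kappa N\sum_i\varphi(t_i).$$

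The equality holds because $\pi_i^{-1/(\alpha-1)}/\sigma_i$, $\ \pi_it_i^{\alpha-1}$ and $\sigma_i^{\alpha-1}$ all equal $t_i^{(\alpha-1)/(\alpha+1)}$. Letting $N\to\infty$ gives $\varepsilon\ge\Gamma_\alpha\kappa$, which rearranges to the claim. ∎

**Proposition 1.** *Fix $\alpha$ and let $0<\eta\le1/2$. Every algorithm has ratio $1+\Omega(\eta)$ on some input with $\xi=0$ and error at most $\eta$, even if it knows $\eta$.*

*Proof.* Predict two jobs with window $[0,1)$ and workloads $\eta/2$ and $1-\eta/2$. The first prediction is exact. The second job has deadline $1$ and arrives at time $\eta/2$ or at time $\eta$. On $[0,\eta/2)$ the optimal speed is then $1$ or $1/2$, respectively. The algorithm's speed $s$ on this interval is the same in both cases, so in one of them its average differs from $s^*$ by at least $1/4$.

Optimality of $s^*$ gives $\int(s^*)^{\alpha-1}(s-s^*)\ge0$. Hence the excess energy is at least

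$$\int\big(s^\alpha-(s^*)^\alpha-\alpha(s^*)^{\alpha-1}(s-s^*)\big).$$

The integrand is nonnegative and strictly convex in $s$, and vanishes at $s=s^*$. By Jensen's inequality, $[0,\eta/2)$ contributes $\Omega(\eta)$. Finally, $\mathrm{OPT}=O(1)$. ∎

## 5 The Whole Trade-off for Large $\alpha$

We formulate bidding over finite target sets, with predicted target $1$. Let $\mathcal T\subset(0,\infty)$ be finite with $1\in\mathcal T$. A *strategy* is an increasing sequence of bids from $\mathcal T$ that ends with $\max\mathcal T$. For $T\in\mathcal T$, let $\mathrm{cost}(T)$ be the sum of the bids up to and including the first one that is at least $T$.

For $c>1$, let $\beta(c)$ be the least $r$ such that every such $\mathcal T$ admits a random strategy with

$$\mathbb E\,\mathrm{cost}(1)\le c\qquad\text{and}\qquad\mathbb E\,\mathrm{cost}(T)\le rT\quad\text{for all }T\in\mathcal T.$$

Bidding the powers of $c/(c-1)$, rounded down to targets, shows that $\beta(c)$ is finite. Mixing strategies shows that $\beta$ is convex, and hence continuous on $(1,\infty)$. Since the cost is monotone in $T$, the two conditions together say that $\mathbb E\,\mathrm{cost}(T)\le\Psi(T)$ on $\mathcal T$, where

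$$\Psi(T)=\min\{c,rT\}\quad(0\le T\le1),\qquad\Psi(T)=rT\quad(T>1).$$

**Lemma 9.** *Let $c>1$ and $r=\beta(c)$. As $\alpha\to\infty$, there is an algorithm that is $(c+o(1))^\alpha$-consistent and $(r+o(1))^\alpha$-robust.*

*Proof. Step 1: smoothing the predicted speed.* Put $f=\hat s^{\alpha/2}$ and $\tilde s=(\mathcal Mf)^{2/\alpha}$. Then $\tilde s>0$ and $\tilde s\ge\hat s$. By (F4) with $p=2$, we have $\|\tilde s\|^\alpha=O(\hat{\mathcal E})$ with an absolute constant.

The function $\tilde s$ oscillates little, by an argument in the spirit of Coifman and Rochberg [8]. Let $W$ be a window and $m=\inf_W\mathcal Mf>0$. Suppose that an interval $I$ meets $W$ and that $f$ has average above $\alpha m$ on $I$. The average on $I\cup W$ is at most $m$, so $\alpha|I|<|I|+|W|$. For $\alpha\ge2$ this forces $I\subseteq3W$. Applying (F4) to the restriction of $f$ to $3W$ gives

$$\big|\{t\in W:\mathcal Mf(t)>\alpha m\}\big|\le\frac{2\cdot3|W|m}{\alpha m}=\gamma|W|,\qquad\gamma:=\frac6\alpha.$$

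Thus, outside a $\gamma$ fraction of $W$, the values of $\ln\tilde s$ lie in an interval of length $2\ln\alpha/\alpha$. Assume from now on that $\gamma<1/2$.

*Step 2: classes.* Let $\delta=\alpha^{-1/2}$. For a shift $\zeta\in[0,1)$ and $i\in\mathbb Z$, put

$$H_i=e^{\delta(i+\zeta)},\qquad G_i=\{H_{i-1}<\tilde s\le H_i\}.$$

Job $j$ has *class* $i$ if $|W_j\cap G_i|\ge(1-\gamma)|W_j|$. By Step 1, for uniformly random $\zeta$ each job is without a class with probability at most $q=2\ln\alpha/\sqrt\alpha$.

For $t\in G_i$, let $m(t)$ be the largest top label $v_j$ of a class-$i$ job with $t\in W_j$, or $0$ if there is none. Define

$$s_\zeta(t)=\frac{H_i\,\Psi\big(m(t)/H_i\big)}{1-2\gamma}.$$

This speed can be computed online.

*Step 3: $s_\zeta$ suffices for the jobs that have a class.* Fix $i$. Let $\mathcal T$ consist of $1$ and the numbers $v_j/H_i$ for jobs of class $i$. Given a strategy $b_1<b_2<\cdots$ with $b_0=0$, let group $k$ contain the class-$i$ jobs with $b_{k-1}<v_j/H_i\le b_k$.

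Give group $k$ the speed $H_ib_k/(1-2\gamma)$ at those times of $G_i$ that lie in one of its windows. For any interval $I$, apply Lemma 3(a) and (F3) to the union of the group's windows contained in $I$. This shows that (F1) holds for the group. The total speed at $t\in G_i$ is at most $H_i\,\mathrm{cost}(m(t)/H_i)/(1-2\gamma)$, where $\mathrm{cost}(0)=0$. Averaging over a random strategy whose expected cost is at most $\Psi$ proves the claim.

*Step 4: the algorithm.* Run EDF at speed $\int_0^1s_\zeta\,d\zeta+q\,s_L$, where $s_L$ is the speed of Layers on the whole instance. On each interval $I$, the first term supplies at least $(1-q)w(I)$ and the second at least $q\,w(I)$. So the schedule is feasible.

The second term has norm at most $qe\,\mathrm{OPT}^{1/\alpha}$, and $q=o(1)$. By Lemma 3(c), $m\le s^*$. Hence $s_\zeta\le rs^*/(1-2\gamma)$ on every input, which gives the robustness. If the prediction is exact, then $m\le\hat s\le H_i$ on $G_i$. Hence $s_\zeta\le ce^\delta\tilde s/(1-2\gamma)$, which gives the consistency. ∎

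**Lemma 10.** *Let $c>1$ and $0<r<\beta(c)$. For all large $\alpha$, no algorithm is both $c^\alpha$-consistent and $r^\alpha$-robust.*

*Proof.* For some $\mathcal T=\{T_1<\dots<T_N\}$, no random strategy has expected cost at most $\Psi$. By the separating hyperplane theorem there are weights $\ell_i\ge0$ with sum $1$ such that

$$Z:=\min_{\text{strategies}}\sum_i\ell_i\,\mathrm{cost}(T_i)>\sum_i\ell_i\Psi(T_i).\tag{5}$$

After a small perturbation, all $\ell_i$ are positive. Put $r_i=\sum_{k<i}\ell_k$, $Z_0=0$, and

$$Z_i=\min_{1\le k\le i}\big\{Z_{k-1}+T_i(1-r_k)\big\}.$$

The sequence $Z_i$ is strictly increasing. A bid that follows the bid $T_{k-1}$ is paid for exactly the targets $T_k,\dots,T_N$, whose total weight is $1-r_k$. Hence $Z_N=Z$.

Let $J$ consist of jobs $i=1,\dots,N$ with window $[r_i,1)$ and workload $Z_i-Z_{i-1}$. By the recurrence and (F1), the first $i$ jobs are feasible at speed $T_i$. So $\mathrm{OPT}(J^i)\le2T_i^\alpha$ once $D$ is large. Give the algorithm the prediction $J^{i_0}$, where $T_{i_0}=1$.

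Let $s_i$ be its average speed on $[r_i,r_i+\ell_i)$ when the input is $J$. Robustness on $J^i$ gives $\ell_is_i^\alpha\le2(rT_i)^\alpha$. For $i\le i_0$, consistency gives $\ell_is_i^\alpha\le2c^\alpha$. All work must be completed, so

$$Z\le\sum_i\ell_is_i\le\sum_i\ell_i\,(2/\ell_i)^{1/\alpha}\,\Psi(T_i).$$

The weights do not depend on $\alpha$, so this contradicts (5) for large $\alpha$. ∎

Lemma 10 gives the lower bound in Theorem 4. For the upper bound, apply Lemma 9 with $c'<c$ and let $c'\to c$, using the continuity of $\beta$.

## 6 Conclusion

Labelling work by its marginal optimal speed yields an asymptotically optimal online algorithm. Combined with adaptive shrinking, it yields a consistent, robust and smooth algorithm for predicted windows and workloads, with no tolerance parameter. We have determined the optimal trade-off to leading order as the consistency tends to $1$, and its exponential rate at every consistency $c^\alpha$ with fixed $c>1$.

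The exact curve for fixed $\alpha$ remains open. So does the exact ratio without predictions, which for $\alpha=3$ now lies between $2.46$ and $2.82$. Our algorithms are stated in continuous form, and we have not studied their running time.

## References

1. S. Angelopoulos, B. Simon. Learning-augmented online bidding in stochastic settings. arXiv:2510.25582, 2025.
2. A. Antoniadis, P. Jabbarzade, G. Shahkarami. A novel prediction setup for online speed-scaling. SWAT 2022. arXiv:2112.03082.
3. E. Balkanski, N. Perivier, C. Stein, H.-T. Wei. Energy-efficient scheduling with predictions. NeurIPS 2023. arXiv:2402.17143.
4. É. Bamas, A. Maggiori, L. Rohwedder, O. Svensson. Learning augmented energy minimization via speed scaling. NeurIPS 2020. arXiv:2010.11629.
5. N. Bansal, H.-L. Chan, D. Katz, K. Pruhs. Improved bounds for speed scaling in devices obeying the cube-root rule. *Theory of Computing* 8:209–229, 2012.
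6. N. Bansal, T. Kimbrel, K. Pruhs. Speed scaling to manage energy and temperature. *J. ACM* 54(1), 2007.
7. M. Chrobak, C. Kenyon, J. Noga, N. Young. Incremental medians via online bidding. *Algorithmica* 50, 2008.
8. R. Coifman, R. Rochberg. Another characterization of BMO. *Proc. AMS* 79, 1980.
9. M. Degryse, I. Saakour, C. Dürr, S. Angelopoulos. The Pareto frontier of randomized learning-augmented online bidding. arXiv:2605.06106, 2026.
10. S. Fujishige. *Submodular Functions and Optimization*. 2nd ed., Elsevier, 2005.
11. A. Gupta, R. Krishnaswamy, K. Pruhs. Online primal-dual for non-linear optimization with applications to speed scaling. WAOA 2012. arXiv:1109.5931.
12. T. Lykouris, S. Vassilvitskii. Competitive caching with machine learned advice. ICML 2018.
13. M. Purohit, Z. Svitkina, R. Kumar. Improving online algorithms via ML predictions. NeurIPS 2018.
14. F. Yao, A. Demers, S. Shenker. A scheduling model for reduced CPU energy. FOCS 1995.

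## Appendix A: Constructing the Labels

We prove Lemma 3 by uncrossing, a standard method for submodular functions [10]. For a region $U$ and $u\ge0$, define

$$F_j(U,u)=\sum_{i\le j:\,W_i\subseteq U}w_i-u|U|,\qquad X_j(u)=\max_UF_j(U,u),\qquad y_j(u)=w_j-X_j(u)+X_{j-1}(u).$$

The maximum is attained on a union of windows, possibly the empty one. So $y_j$ is continuous, piecewise linear, and determined by jobs $1,\dots,j$. Also $y_j(0)=0$, and $y_j(u)=w_j$ for large $u$.

For $u\le u'$ and regions $A,B$ we have

$$F_j(A\cup B,u)+F_{j-1}(A\cap B,u')\ge F_{j-1}(A,u)+F_j(B,u').\tag{6}$$

Indeed, each workload is counted on the left at least as often as on the right, and $u|A\cup B|+u'|A\cap B|\le u|A|+u'|B|$.

Choose $A$ and $B$ to maximize the two terms on the right of (6). This gives $X_j(u)+X_{j-1}(u')\ge X_{j-1}(u)+X_j(u')$, that is, $y_j(u)\le y_j(u')$. Hence $y_j$ is the distribution function of a measure $\nu_j$ on $(0,\infty)$ of mass $w_j$.

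**(a)** Let $X_j^U(u)$ be the maximum of $F_j(\cdot,u)$ over the regions contained in $U$. Apply (6) with $u'=u$, where $A$ attains $X_{j-1}(u)$ and $B\subseteq U$ attains $X_j^U(u)$. We get

$$w_j-y_j(u)\ge X_j^U(u)-X_{j-1}^U(u).$$

The right side is zero when $W_j\not\subseteq U$. Let $n$ be the number of jobs. Summing over the jobs with $W_j\subseteq U$ therefore gives

$$w(U)-\sum_{j:W_j\subseteq U}y_j(u)\ge X_n^U(u)\ge w(U)-u|U|.$$

**(b)** Since $w(U)\le\int_Us^*$ for every region $U$,

$$\sum_j\nu_j\big((u,\infty)\big)=X_n(u)\le\int(s^*-u)^+.$$

Multiply by $\alpha(\alpha-1)u^{\alpha-2}$ and integrate over $u>0$. The left side becomes $\sum_j\int\alpha v^{\alpha-1}d\nu_j$, and the right side becomes $\int(s^*)^\alpha$.

**(c)** Let $u$ be the speed of job $j$ in the YDS schedule, and let $V=\{s^*>u\}$. By (F2), a job whose window is not contained in $V$ runs at speed at most $u$, and hence outside $V$. So for any region $U$, the jobs whose windows lie in $U$ but not in $V$ have total workload at most $u|U\setminus V|$. It follows that $F_i(U,u)\le F_i(U\cap V,u)$, and therefore $X_i(u)=X_i^V(u)$ for every $i$.

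Job $j$ runs outside $V$, so $W_j\not\subseteq V$. Hence $X_j(u)=X_{j-1}(u)$ and $y_j(u)=w_j$. Thus $v_j\le u$, and $u\le s^*$ on $W_j$ by (F2). ∎
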